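\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bS}{\mathbf S}
\newcommand{\bB}{\mathbf B}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\title[Bound states in boundary Liouville CFT]{Bound states in boundary Liouville CFT: the open string spectrum and the conformal bootstrap}
\author{Claude}
\date{Autonomous unpublished manuscript}

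\begin{document}

\begin{abstract}
We determine the spectrum of Liouville conformal field theory on a strip, for all $\gamma\in(0,2)$, all $\mu>0$ and all boundary cosmological constants larger than $-\sqrt{\mu/\sin(\pi\gamma^2/4)}$. The Hilbert space is a direct integral of Verma modules plus an explicit finite sum of Verma modules. These discrete modules are the bound states predicted by Teschner in 2000. We identify them with residues of the half-disk amplitude, compute their norms, and prove a conformal bootstrap formula in which they appear as discrete terms. The proof does not use the quadratic form of the Hamiltonian. It turns Cardy's duality between the two channels of the annulus into a formula for the spectral measure.
\end{abstract}

\maketitle

\section{Introduction}

A boundary conformal field theory (CFT) attaches a Hilbert space to each pair of boundary conditions, namely the space of states on a strip. Its decomposition into Virasoro representations, the \emph{open string spectrum}, tells which intermediate states enter the conformal bootstrap. Cardy \cite{Cardy} observed that this spectrum can be read from the annulus partition function. Teschner \cite{Teschner} applied the idea to Liouville CFT with the boundary conditions of \cite{FZZ}. He predicted that when the boundaries are attractive enough, finitely many discrete representations appear below the continuous spectrum. This has no counterpart on closed surfaces, where the spectrum is purely continuous \cite{GKRV1}. The purpose of this paper is to prove this prediction for the probabilistic construction of the theory.

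\subsection{Liouville CFT with boundary}
Fix $\gamma\in(0,2)$ and $\mu>0$, and set
\[
b=\frac\gamma2,\qquad Q=b+\frac1b,\qquad \mathbf c_L=1+6Q^2,\qquad \mu_*=\sqrt{\frac{\mu}{\sin\pi b^2}} .
\]
The Liouville path integral on a surface $\Sigma$ is a Gaussian Free Field (GFF) with Neumann boundary condition, weighted by $e^{-U}$, where
\[
U=\mu\int_\Sigma e^{\gamma\phi}\,{\rm dv}_g+\int_{\partial\Sigma}\mu_B\,e^{\frac\gamma2\phi}\,{\rm d}\ell_g .
\]
The two exponentials are Gaussian Multiplicative Chaos (GMC) measures, and $\mu_B$ is piecewise constant. For $\mu_B\ge0$, Guillarmou, Rhodes and Wu \cite{GRW1} constructed the Segal amplitudes of this theory. The amplitudes of half-annuli are operators $\bS_f$ on a Hilbert space $\cH_+$, indexed by conformal maps $f$. The round half-annuli form a semigroup $e^{-t\bH_+}$, whose generator is the \emph{boundary Hamiltonian}.

We allow the values $\mu_1,\mu_2$ of $\mu_B$ on the two sides of the strip to be any real numbers larger than $-\mu_*$. The potential $U$ is then no longer bounded below. Write
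\begin{equation}\label{param}
\mu_i=\mu_*\cos(2\pi b s_i),\qquad s_i\in[0,\tfrac1{2b})\cup i\R_+ ,
\end{equation}
and define
\[
\kappa_n=s_1+s_2-\frac Q2-nb,\qquad h_n=\frac{Q^2}4-\kappa_n^2,\qquad \cN=\{n\ge0:\ \kappa_n\in(0,\infty)\}.
\]
The set $\cN$ is finite. It is non-empty exactly when $s_1,s_2$ are real and $s_1+s_2>Q/2$. For $n\in\cN$ one has $\kappa_n<Q/2$, so $h_n>0$. We put $\kappa_+=\max(0,\operatorname{Re}\kappa_0)$.

\subsection{The open string spectrum}
For $h>0$, let $\cV_h$ be the Hilbert space completion of the Verma module with central charge $\mathbf c_L$ and highest weight $h$. Conformal maps act on it by operators $\pi(f)$, recalled in Section \ref{s:half}.

\begin{theorem}[\textbf{Spectrum}]\label{t:spec}
Let $\gamma\in(0,2)$, $\mu>0$ and $\mu_1,\mu_2>-\mu_*$. The operators $\bS_f$ are bounded on $\cH_+$, and there is a unitary map
\[
W:\ \int_{\R_+}^{\oplus}\cV_{\frac{Q^2}4+P^2}\,\frac{{\rm d}P}{2\pi}\ \oplus\ \bigoplus_{n\in\cN}\cV_{h_n}\ \longrightarrow\ \cH_+
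\]
which intertwines $L_0$ with $\bH_+$, and $\pi(f)$ with $\bS_f$ for every $f$.
\end{theorem}

The discrete modules have a path integral description. Let $\Psi_k$ be the amplitude of the half-disk with a boundary insertion of weight $\beta=Q-2k$ at the origin, normalized as in \eqref{psiprob}. Let $S_b$ be the double sine function.

\begin{theorem}[\textbf{Bound states}]\label{t:bound}
The amplitude $\Psi_k$ is finite for $k>\kappa_+$ and extends meromorphically to a neighborhood of $(0,\infty)$. Its poles on $(0,\infty)$ are exactly the $\kappa_n$, $n\in\cN$, and they are simple. The residue at $\kappa_n$ belongs to $\cH_+$ and is a highest weight vector of $W\cV_{h_n}$. Its squared norm is
\begin{equation}\label{Nn}
N_n=\Big(\pi\mu\frac{\Gamma(b^2)}{\Gamma(1-b^2)}\Big)^{\frac{\kappa_n}b}\,
\frac{S_b(2s_1-nb)\,S_b(2s_2-nb)}{b\,\Gamma(2b\kappa_n)\,\Gamma(1+2\kappa_n/b)}\,
\prod_{j=1}^n\frac{\sin\pi b(2\kappa_n+jb)}{\sin\pi jb^2}.
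\end{equation}
\end{theorem}

In particular $\inf\operatorname{spec}\bH_+=Q^2/4-\kappa_+^2$, and the model has a binding transition on the line $s_1+s_2=Q/2$. Beyond this line there is a positive square integrable ground state, separated from the rest of the spectrum by a gap. Its Doob transform defines a stationary law for the Liouville field on the infinite strip.

\subsection{Conformal bootstrap}
Theorem \ref{t:boot} expresses correlation functions on bordered surfaces in terms of this spectrum. For the disk with four boundary insertions $\beta_i=Q-2k_i$ it takes the form
\begin{multline*}
\Big\langle\prod_{i=1}^4V_{\beta_i}\Big\rangle=\int_0^\infty C(k_1,k_2,iP)\,C(-iP,k_3,k_4)\,\mathcal F\big(\tfrac{Q^2}4+P^2\big)\frac{{\rm d}P}{2\pi}\\
+\sum_{n\in\cN}\frac1{N_n}\Res_{k=\kappa_n}C(k_1,k_2,k)\,\Res_{k=\kappa_n}C(k,k_3,k_4)\,\mathcal F(h_n).
\end{multline*}
Here $C$ is the Ponsot--Teschner structure constant and $\mathcal F$ is the conformal block, which does not depend on the cosmological constants. The set $\cN$ refers to the two arcs met by the cut.

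\subsection{Earlier work}
The closest result is the recent paper \cite{GRW2}, which proves the spectral resolution and the bootstrap for $\mu_B\ge0$, with the restriction $\gamma<\sqrt2$ when $\mu>0$. There are no bound states in that range. The restriction on $\gamma$ comes from the domain of the quadratic form of $\bH_+$, and plays no role here. In physics, the discrete spectrum was found in \cite{Teschner} and studied semiclassically in \cite{DJ}. To our knowledge no rigorous result on it was available.

We use the gluing theorem of \cite{GRW1} and two exact formulas for $\mu_B>0$: the annulus formula of Wu \cite{Wu}, which relies on \cite{ARS}, and the three-point formula of Ang, Remy, Sun and Zhu \cite{ARSZ}. Continuing eigenstates from a probabilistic region to the spectrum is an idea of \cite{GKRV1}. Describing highest weight modules through the semigroup of annuli goes back to Segal and Neretin \cite{Segal,Neretin}.

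The bound $\mu_i>-\mu_*$ is the natural limit of the path integral, see Remark \ref{r:sharp}. Teschner's formula also makes sense for $s_i\ge\frac1{2b}$, by continuation to another sheet of \eqref{param}; we do not treat those values. Our bootstrap theorem is stated for boundary insertions and boundary cuts only.

\subsection{Organisation of the paper}
Section \ref{s:back} recalls the results that we use. In Section \ref{s:neg} we show that amplitudes with $\mu_B>-\mu_*$ are Hilbert--Schmidt perturbations of truncated free amplitudes.

Section \ref{s:meas} contains the main idea. The $\mu_1$-derivative of the resolvent of $\bH_+$ is, up to sign, a strictly positive operator. Its trace against the spectral projections is therefore a measure with the same null sets as the spectral measure, and the annulus formula computes this measure exactly. This locates all eigenvalues, including the embedded ones, and excludes singular continuous spectrum.

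We construct the primary states in Section \ref{s:prim}. In Section \ref{s:desc} we construct their descendants and prove completeness by counting. Section \ref{s:boot} proves the bootstrap formula.

\section{Background and notations}\label{s:back}

\subsection{Amplitudes}
We use the surfaces with corners, admissible metrics and parametrized Dirichlet boundaries of \cite[Section 2]{GRW1}. A field on a Dirichlet half-circle is written
\[
\tilde\varphi(\theta)=c+\sum_{n\ge1}\sqrt{2/n}\,x_n\cos n\theta .
\]
The Hilbert space is $\cH_+=L^2(\R\times\Omega,{\rm d}c\otimes\mathbb P)$, where under $\mathbb P$ the $x_n$ are independent standard Gaussians. The operator $\mathbf P=\sum_n n\,\partial_{x_n}^*\partial_{x_n}$ has eigenvalues $j\ge0$ with multiplicity $p(j)$, the number of partitions of $j$. We set
\[
Z(t)=\sum_jp(j)e^{-tj},\qquad J=\mathbf 1_{\{c<0\}},\qquad \cH^\rho=e^{-\rho c}\cH_+,\qquad \Delta(k)=\tfrac{Q^2}4-k^2 .
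\]
A boundary insertion of weight $\beta=Q-2k$ has conformal weight $\Delta(k)$.

For a nonnegative functional $F$ of the field, let $\cA^{\rm fr}_\Sigma(F)$ be the amplitude of \cite[Definition 5.8]{GRW1} with $\mu=\mu_B=0$, curvature terms included. If $\Sigma$ has no Dirichlet boundary, this is a $\sigma$-finite measure, denoted $\LF_\Sigma$. For real $\mu_B$, the Liouville amplitude is $\cA_\Sigma=\cA_\Sigma^{\rm fr}(e^{-U})\in(0,\infty]$. We write $\cA_\Sigma^{\rm fr}$ for $\cA_\Sigma^{\rm fr}(1)$.

A \emph{geometric constant} is a positive number that depends neither on the cosmological constants nor on the weights. The following facts hold.

\begin{itemize}
\item[(A1)] \textbf{Gluing} \cite[Proposition 6.1]{GRW1}. If $\Sigma$ is obtained by gluing $\Sigma_1$ to $\Sigma_2$, then $\cA_\Sigma^{\rm fr}(F_1\otimes F_2)$ is a geometric constant times the integral of $\cA^{\rm fr}_{\Sigma_1}(F_1)\cA^{\rm fr}_{\Sigma_2}(F_2)$ over the fields on the glued curves.
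\item[(A2)] \textbf{Conformal covariance} \cite[Proposition 5.9]{GRW1}, \cite{HRV,Wu1}. A conformal change of metric, trivial on the Dirichlet boundary, shifts the field by a smooth function and leaves $U$ unchanged. It multiplies the amplitude by $\Lambda\prod_y\lambda_y^{\Delta(k_y)}$, where $y$ runs over the insertions and $\Lambda,\lambda_y$ are geometric constants.
\item[(A3)] \textbf{Gaussian bound} \cite[Remark 5.13]{GRW1}, \cite{GKRV2}. Let $\Sigma$ be connected, without insertions, with non-empty Dirichlet boundary containing $d$ half-circles. Put $\varsigma(\Sigma)=-Q(\chi(\Sigma)-d/2)$. If $c_1,c_2,\dots$ are the zero modes on the Dirichlet components, then
\[
\cA_\Sigma^{\rm fr}\le e^{\varsigma c_1-a\sum_i(c_i-c_1)^2}\,B(\varphi)
\]
for some $a>0$ and some square integrable function $B$ of the non-zero modes.
\end{itemize}
Facts (A1) and (A2) are identities between Gaussian measures, valid for all nonnegative functionals. They therefore apply to $\cA_\Sigma$ for any real $\mu_B$.

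Without insertions, $\LF_\Sigma$ is a multiple of the law of $c+X$, where $X$ is a Neumann GFF plus a smooth function and $c$ has distribution $e^{-Q\chi(\Sigma)c}{\rm d}c$. The GMC area $A$ and length $L$ of $X$ have some finite positive moment, and the area of an open set has all negative moments \cite{HRV,RV}.

\subsection{Half-annuli and Virasoro modules}\label{s:half}
Let $\mathcal S$ be the semigroup of maps $f$ that are holomorphic and injective near $\overline\D$, real on the real axis, and satisfy $f(0)=0$, $f'(0)>0$, $f(\overline\D)\subset\D$. Let $\phi$ be the GFF on the half-disk $\D^+$ with value $\tilde\varphi$ on the half-circle $\mathbb T^+$ and Neumann condition on $[-1,1]$. Take $\mu_B=\mu_1$ on $(0,1]$ and $\mu_B=\mu_2$ on $[-1,0)$, and set
\[
\bS_fF(\tilde\varphi)=e^{-\frac Q2c}\,\E\Big[(e^{\frac Q2c}F)\big((\phi\circ f+Q\log|f'|)|_{\mathbb T^+}\big)\,e^{-U(\D^+\setminus f(\D^+))}\Big].
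\]
By (A1) and (A2), applied to the decomposition of $\D^+$ along $f(\mathbb T^+)$, the kernel of $\bS_f$ is a geometric constant times the amplitude of the half-annulus $\D^+\setminus f(\D^+)$. The Markov property gives $\bS_f\bS_g=\bS_{f\circ g}$.

For $f(z)=e^{-t}z$, Girsanov's theorem gives the semigroup of \cite[Section 7.2]{GRW1}:
\begin{equation}\label{FK}
\bS_{f}=e^{-tQ^2/4}\,T_t,\qquad T_tF(x)=\E_x\big[F(\tilde\varphi_t)e^{-U_t}\big].
\end{equation}
Here $\tilde\varphi_t$ is the Markov process with generator $\partial_c^2-\mathbf P$, and $U_t=\mu A+\mu_1L_1+\mu_2L_2$ is the potential of the rectangle $[0,t]\times[0,\pi]$.

Let $\LF_t$ be the law of $c+X$, where $c$ has Lebesgue distribution and $X$ is the Neumann GFF on the flat cylinder $(\R/t\mathbb Z)\times[0,\pi]$. Integrating the bridges of $\tilde\varphi_t$ from $x$ to $x$ against the diagonal of the free kernel gives the loop measure
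\begin{equation}\label{loop}
\mathrm M_t=\frac{Z(t)}{\sqrt{4\pi t}}\,\LF_t .
\end{equation}

For $h>0$ the Verma module is irreducible and unitary \cite{KR}. We denote its unit highest weight vector by $v_h$. On vectors of finite level, $f\mapsto\pi(f)$ is the usual representation of changes of coordinate, in which $z^{n+1}\partial_z$ acts as $L_n$ for $n\ge0$. Define $\xi_{h,j}(f)$, a vector of level $j$, by
\[
\langle X,\xi_{h,j}(f)\rangle=\langle\pi(f)X,v_h\rangle\quad\text{for all $X$ of level $j$},
\]
and put formally $\xi_h(f)=\sum_j\xi_{h,j}(f)$. We need two elementary properties.
\begin{itemize}
\item As $f$ varies, the $\xi_{h,j}(f)$ span level $j$. Indeed, a vector $X$ orthogonal to all of them satisfies $\langle L_{n_1}\cdots L_{n_r}X,v_h\rangle=0$ for all $n_i>0$, and so vanishes by irreducibility.
\item The number $\sigma_j(h;f,g)=\langle\xi_{h,j}(f),\xi_{h,j}(g)\rangle$ is $(f'(0)g'(0))^h$ times a polynomial in $h$.
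\end{itemize}

When $\mu=\mu_B=0$, the operator $\bS_f^{\rm fr}$ commutes with translations in $c$. By (A3) it acts boundedly on each fibre $e^{iPc}L^2(\Omega)$. This action is the Feigin--Fuchs representation (see \cite{BGKRV} for circles and \cite{GRW2} for half-circles):
\begin{itemize}
\item[(A4)] For real $P$ and $h=Q^2/4+P^2$, there is a unitary map $e^{iPc}L^2(\Omega)\to\cV_h$ that sends $e^{iPc}$ to $v_h$, $h+\mathbf P$ to $L_0$, and $\bS_f^{\rm fr}$ to $\pi(f)$.
\end{itemize}
A Gaussian computation also gives $\bS_f^{\rm fr}e^{-kc}=f'(0)^{\Delta(k)}e^{-kc}$ for all $k$.

\subsection{Two exact formulas}
In this subsection $\mu_B>0$. Theorem 1.3 of \cite{Wu}, with the FZZ formula of \cite{ARS} inserted, states that
\begin{equation}\label{Wu}
\LF_t[L_1L_2e^{-U}]=K(t)\int_0^\infty\partial_{\mu_1}\partial_{\mu_2}\Big(\frac{\cosh(s_1x)\cosh(s_2x)}{\sinh(bx/2)\sinh(x/2b)}\Big)e^{-\frac{x^2}{4t}}\,{\rm d}x ,
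\end{equation}
where $K(t)$ does not depend on $\mu_1,\mu_2$.

Let $C(k_1,k_2,k_3)$ be the boundary three-point constant of the disk, with weights $\beta_i=Q-2k_i$, for $k_i>0$ and $\sum k_i<Q/2$. By \cite[Theorem 1.1]{ARSZ} it is given by the formula of Ponsot and Teschner \cite{PT}. This formula is meromorphic in the $k_i$ and in the three boundary parameters, and $C$ will denote this continuation. If $s_1,s_2$ are the parameters of the arcs adjacent to the first insertion, the formula satisfies
\begin{equation}\label{refl}
C(k,k_2,k_3)=R(k)\,C(-k,k_2,k_3),
\end{equation}
where $R$ is the reflection coefficient of \cite{FZZ}:
\begin{equation}\label{R}
R(k)=\Big(\pi\mu\, b^{2-2b^2}\frac{\Gamma(b^2)}{\Gamma(1-b^2)}\Big)^{\frac kb}\,\frac{\Gamma_b(-2k)}{\Gamma_b(2k)}\prod_{\pm,\pm}S_b\big(\tfrac Q2+k\pm s_1\pm s_2\big).
\end{equation}
Here $S_b(x)=\Gamma_b(x)/\Gamma_b(Q-x)$. We recall that $S_b>0$ on $(0,Q)$, that $\Res_0S_b=1/2\pi$, and that
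\begin{equation}\label{shift}
S_b(x+b)=2\sin(\pi bx)\,S_b(x),\qquad \frac{\Gamma_b(x+Q)}{\Gamma_b(x)}=\frac{2\pi\, b^{(b-1/b)x-1}}{\Gamma(bx)\Gamma(1+x/b)} .
\end{equation}

\section{Amplitudes with negative boundary cosmological constants}\label{s:neg}

\subsection{The annulus}
Put
\[
\vartheta=-\frac{\partial s_1}{\partial\mu_1}=\frac1{2\pi b\mu_*\sin(2\pi bs_1)},\qquad
G(x)=\vartheta\,\frac{\sinh(s_1x)\cosh(s_2x)}{\sinh(bx/2)\sinh(x/2b)} .
\]
The function $G$ is even in $s_1$ and in $s_2$. It is therefore analytic in $\mu_1,\mu_2\in(-\mu_*,\infty)$.

\begin{lemma}\label{l:ann}
For $\mu_1,\mu_2>-\mu_*$ and $t>0$,
\begin{equation}\label{ann}
\LF_t[L_1e^{-U}]=\int_0^\infty xG(x)\,e^{-\frac{x^2}{4t}}\,{\rm d}x .
\end{equation}
Moreover $\LF_t[(e^{-U}-1)_+]<\infty$.
\end{lemma}

\begin{proof}
Suppose first that $\mu_1,\mu_2>0$. Integrating over the zero mode gives $\LF_t[L_1e^{-\mu_1L_1}]=1/(b\mu_1)$. By dominated convergence, $\LF_t[L_1e^{-U}]\to0$ as $\mu_2\to\infty$, and $\mu_1\LF_t[L_1e^{-U}]\to1/b$ as $\mu_1\to\infty$.

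The right side of \eqref{ann} tends to $0$ as $\mu_2\to\infty$, by the Riemann--Lebesgue lemma. Integrating \eqref{Wu} in $\mu_2$ thus gives \eqref{ann} up to the factor $K(t)$. Now let $s_1\to i\infty$. Since $x/(\sinh(bx/2)\sinh(x/2b))\sim4/x$ at $0$, Dirichlet's integral shows that $\mu_1$ times the right side of \eqref{ann} tends to $\frac1{2\pi b}\cdot4\cdot\frac\pi2=\frac1b$. Hence $K(t)=1$.

For general $\mu_1,\mu_2>-\mu_*$, replace $\mu_i$ by $\mu_i+r$. The left side of \eqref{ann} becomes the Laplace transform in $r$ of a positive measure. For large $r$ it equals the right side, which is analytic near $[0,\infty)$. By Landau's theorem \cite[Chapter II, Theorem 5b]{Widder}, the abscissa of convergence of such a transform is a singular point. It is therefore negative, and \eqref{ann} holds at $r=0$.

The last claim follows from $(e^{-U}-1)_+\le\mu_*(L_1+L_2)e^{-U}$.
\end{proof}

\begin{remark}\label{r:sharp}
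As $\mu_1\downarrow-\mu_*$ we have $\vartheta\to\infty$, and the right side of \eqref{ann} tends to $+\infty$. (For imaginary $s_2$, use that $x/\sinh x$ has a positive Fourier transform.) So the annulus one-point function is infinite for $\mu_1\le-\mu_*$.
\end{remark}

\subsection{General surfaces}

\begin{proposition}\label{p:est}
Let $\Sigma$ be a connected surface with corners, without insertions, whose Dirichlet and Neumann boundaries are both non-empty. Let $\mu_B$ be constant on each Neumann component, with $\operatorname{Re}\mu_B>-\mu_*$. There is $\eps_0>0$ such that
\[
e^{\sum_ia_ic_i}\big(\cA_\Sigma-\mathbf 1_{\{c_1<0\}}\cA^{\rm fr}_\Sigma\big)\in L^2\qquad\text{whenever}\quad\varsigma(\Sigma)+\sum_ia_i>-\eps_0 .
\]
The constant $\eps_0$ is locally uniform in $\mu_B$, and this element of $L^2$ is holomorphic in $\mu_B$.
\end{proposition}

\begin{proof}
Let $\hat\Sigma$ be the double of $\Sigma$ along its Dirichlet boundary. It is a compact surface with Neumann boundary, $\mu_B$ is constant on each boundary circle, and $-Q\chi(\hat\Sigma)=2\varsigma$. Write $\LF=\LF_{\hat\Sigma}$ and $I_n=[n,n+1)$.

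If $m$ is the average of the field on a curve, then $\LF[m\in I_n]=Ce^{2\varsigma n}$. Conditionally on $m\in I_n$, the field $\phi-m$ is Gaussian, is independent of $m$, and has a law that does not depend on $n$.

\emph{Step 1.} We claim that for real $\mu_B>-\mu_*$,
\begin{equation}\label{step1}
\LF[e^{-U};\,c_1\in I_n]\le Ce^{2\varsigma n}\qquad(n\in\mathbb Z).
\end{equation}
By (A2) we may assume that each boundary circle of $\hat\Sigma$ has a flat cylindrical collar. Cut off these collars.

The double of a collar is a flat cylinder. By (A1), the squared $L^2$ norm of the amplitude of a collar over $\{c\in I_n\}$ is a constant times $\LF_t[e^{-U};c\in I_n]$, for some $t$. This is at most a constant times $1+\LF_t[(e^{-U}-1)_+]$, which is finite by Lemma \ref{l:ann} and independent of $n$.

The remaining surface has no Neumann boundary, so $U\ge0$ there. Its amplitude is bounded by (A3), with exponent $2\varsigma$. We glue it back, apply the Cauchy--Schwarz inequality on each unit cube of zero modes, and sum over the cubes. This proves \eqref{step1} with $c_1$ replaced by the average $m$ on the first cutting circle.

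To pass from $m$ to $c_1$, note that $pU$ has parameters $(p\mu,p\mu_B)$, which still satisfy our hypothesis if $p>1$ is close to $1$. The variable $c_1-m$ is Gaussian. H\"older's inequality thus gives
\[
\LF[e^{-U};\,m\in I_l,\ c_1\in I_n]\le Ce^{2\varsigma l-a(n-l)^2}
\]
for some $a>0$. Summing over $l$ proves \eqref{step1}.

\emph{Step 2.} Let $\E_n$ be the expectation under $\LF$ conditioned on $c_1\in I_n$. By (A1), the fields $\tilde\varphi$ on the Dirichlet boundary of $\Sigma$ have density proportional to $(\cA_\Sigma^{\rm fr})^2$ under $\LF$. Given $\tilde\varphi$, the two halves of $\hat\Sigma$ are independent and identically distributed. From now on $U$ and $A$ refer to one half, so that $\cA_\Sigma=\cA_\Sigma^{\rm fr}\,\E[e^{-U}|\tilde\varphi]$.

Put $U'=\operatorname{Re}U-\delta A$. Choose $\delta>0$ and $p>1$ such that the parameters of $pU'$ satisfy our hypothesis, and let $q$ be conjugate to $p$. Then
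\[
|e^{-U}-\mathbf 1_{\{c_1<0\}}|\le(1+e^{-U'})\,Y,\qquad Y=\min(1,|U|)\mathbf 1_{\{c_1<0\}}+e^{-\delta A}\mathbf 1_{\{c_1\ge0\}} .
\]
By \eqref{step1} and conditional independence, $\E_n\big[\E[e^{-pU'}|\tilde\varphi]^2\big]$ is bounded in $n$.

We apply H\"older's inequality, first conditionally on $\tilde\varphi$ and then under $\E_n$. Since $Y\le1$ and the $c_i-c_1$ are Gaussian, the squared norm over $\{c_1\in I_n\}$ of the function in the statement is at most
\[
Ce^{2\varsigma n}\,\E_n\big[e^{2q\sum a_ic_i}\,Y^{2q}\big]^{1/q}\le Ce^{2(\varsigma+\sum a_i)n}\,\E_n[Y]^{1/2q}.
\]
The area scales as $e^{\gamma c_1}$ and the length as $e^{\gamma c_1/2}$. The GMC moment bounds give $\E_n[Y]\le Ce^{\eta n}$ for $n<0$, with some $\eta>0$. They also give $\E_n[Y]\le C_Ne^{-Nn}$ for $n\ge0$ and every $N$. Summing over $n$ proves the claim, with $\eps_0=\eta/4q$.

All bounds are locally uniform in $\mu_B$, and $e^{-U}$ is holomorphic in $\mu_B$. This gives the last assertion.
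\end{proof}

\subsection{The boundary Hamiltonian}
From now on $\mu_1,\mu_2>-\mu_*$. Let $\bK_D$ be the operator $-\partial_c^2+\mathbf P$ on $\{c<0\}$, with Dirichlet condition at $c=0$. Let $T_t^D$ be $e^{-t\bK_D}$, extended by $0$ on $\{c>0\}$. We write $T=T_1$, $T^D=T_1^D$ and $V=T-T^D$.

\begin{proposition}\label{p:semi}
Each $\bS_f$ is bounded on every $\cH^\rho$ and is holomorphic in $(\mu_1,\mu_2)$. One has $T_t=e^{-t\bK}$ for a self-adjoint operator $\bK$ bounded from below. For all small $\eps>0$,
\begin{equation}\label{V}
V:\cH^\rho\to\cH^{\rho'}\ \text{ is Hilbert--Schmidt whenever }\rho'\ge\rho-3\eps .
\end{equation}
Finally, $V$ is trace class on $\cH_+$.
\end{proposition}

We define $\bH_+=\bK+Q^2/4$.

\begin{proof}
A half-annulus has $\varsigma=0$. By (A3), $\bS_f^{\rm fr}$ is bounded on $\cH^\rho$. By Proposition \ref{p:est}, $\bS_f-J\bS_f^{\rm fr}$ is Hilbert--Schmidt from $\cH^\rho$ to $\cH^{\rho'}$ if $\rho'>\rho-\eps_0$. This gives the first claim. It also gives \eqref{V}, and the same bound for $V_t=T_t-T_t^D$, because the kernel of $JT_t^{\rm fr}-T_t^D$ has Gaussian decay in $|c|+|c'|$.

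The $T_t$ form a weakly measurable semigroup of bounded self-adjoint operators. Hence $T_t=T^t$ \cite[Section 22.3]{HP}, and in particular $\|T_t\|$ is bounded for $t\le1$. The same holds with $pU$ in place of $U$, so $e^{-U_t}$ is uniformly integrable on bounded ranges of $c$. Since $U_t\to0$, we get $T_t\to1$ weakly as $t\to0$. This proves the existence of $\bK$.

Lastly,
\[
V=V_{1/2}^2+V_{1/2}T_{1/2}^D+T_{1/2}^DV_{1/2},
\]
and both $V_{1/2}\,e^{\eps|c|}$ and $e^{-\eps|c|}\,T_{1/2}^D$ are Hilbert--Schmidt. So $V$ is trace class.
\end{proof}

By the Kato--Rosenblum theorem \cite[Theorem XI.8]{RS}, the wave operators of the pair $(T,T^D)$ exist and are complete. Therefore
\begin{equation}\label{mult}
\text{the absolutely continuous part of $\bK$ has multiplicity }\sum_{0\le j<\lambda}p(j)\text{ at almost every }\lambda .
\end{equation}

\section{The spectral measure of the boundary Hamiltonian}\label{s:meas}

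For complex $\mu_1$, the kernel of $T_t$ is dominated by the kernel at $\operatorname{Re}\mu_1$. So if $M$ is large, $(\bK+M)^{-1}=\int_0^\infty e^{-Mt}T_t\,{\rm d}t$ is holomorphic in $\mu_1$ near the given value. Define the bounded self-adjoint operator
\[
\bB=-\partial_{\mu_1}(\bK+M)^{-1}=\int_0^\infty e^{-Mt}\dot T_t\,{\rm d}t,\qquad \dot T_tF(x)=\E_x\big[F(\tilde\varphi_t)L_1e^{-U_t}\big].
\]

\begin{lemma}\label{l:pos}
One has $\langle\bB F,F\rangle>0$ for every non-zero $F\in\cH_+$.
\end{lemma}

\begin{proof}
Let $\Phi(r)$ be $\langle(\bK+M)^{-1}F,F\rangle$ computed at $\mu_1+r$, for $r\ge0$. We show that $\Phi$ is convex.

Let $\varphi^{(l)}$ be the truncation of $\tilde\varphi-c$ to its first $l$ modes, and set
\[
\ell_l=\exp\big(bc+b\varphi^{(l)}(0)-\tfrac{b^2}2\E[\varphi^{(l)}(0)^2]\big).
\]
The GMC martingale $\int_0^t\ell_l(\tilde\varphi_s)\,{\rm d}s$ converges to $L_1$ \cite[Section 7.2]{GRW1}. Truncate $\ell_l$ at a level that grows fast enough with $l$. This gives bounded functions $\ell_l\ge0$ for which the convergence still holds in probability.

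Adding $r\int_0^t\ell_l(\tilde\varphi_s)\,{\rm d}s$ to $U_t$ in \eqref{FK} yields the semigroup of $\bK+r\ell_l$. By dominated convergence,
\[
\Phi(r)=\lim_{l\to\infty}\langle(\bK+M+r\ell_l)^{-1}F,F\rangle .
\]
Each function on the right is convex in $r$, hence so is $\Phi$.

Now $\Phi(0)>0$. Since $L_1>0$ almost surely, $\Phi(r)\to0$ as $r\to\infty$. Convexity then forces $\Phi'(0)<0$.
\end{proof}

The next statement is an operator form of Cardy's condition.

\begin{proposition}\label{p:nu}
Let $\lambda_n=-\kappa_n^2$. There is a measure
\[
\nu_0=\nu_{\rm ac}+\sum_{n\in\cN}\frac{\partial\lambda_n}{\partial\mu_1}\,\delta_{\lambda_n},
\]
with $\nu_{\rm ac}$ absolutely continuous and carried by $[0,\infty)$, such that for every Borel set $E$,
\begin{equation}\label{nu}
\Tr\big(\bB^{1/2}\,\mathbf 1_E(\bK)\,\bB^{1/2}\big)=\int_E\frac{\nu({\rm d}\lambda)}{(\lambda+M)^2},\qquad \nu=\sum_{j\ge0}p(j)\,\nu_0(\,\cdot-j).
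\end{equation}
In particular $\bK\ge-\kappa_+^2$, and $\bK$ has no singular continuous spectrum. Its eigenvalues are exactly the numbers $\lambda_n+j$, with $n\in\cN$ and $j\ge0$.
\end{proposition}

\begin{proof}
Put $\zeta(t)=t^{-1}\mathrm M_t[L_1e^{-U}]$. By \eqref{loop} and \eqref{ann},
\[
\zeta(t)=Z(t)\int_0^\infty g_t(x)G(x)\,{\rm d}x,\qquad g_t(x)=\frac{x\,e^{-x^2/4t}}{\sqrt{4\pi}\,t^{3/2}}=\frac2\pi\int_0^\infty P\sin(Px)\,e^{-tP^2}{\rm d}P .
\]
We expand
\[
G(x)=\vartheta\,\frac{(e^{s_1x}-e^{-s_1x})(e^{s_2x}+e^{-s_2x})\,e^{-Qx/2}}{(1-e^{-bx})(1-e^{-x/b})}
\]
at infinity. Since $\operatorname{Re}s_i<\frac1{2b}$, the only terms that do not decay are the $\vartheta e^{\kappa_nx}$ with $\kappa_n\ge0$. Thus
\[
G(x)=2\vartheta\sum_{n\in\cN}\sinh(\kappa_nx)+G_0+G_1(x),
\]
where $G_0$ is a constant and $xG_1(x)$ is bounded and decays exponentially.

The three parts are computed as follows. First, $\int_0^\infty g_t(x)\sinh(\kappa x)\,{\rm d}x=\kappa e^{t\kappa^2}$, and $2\vartheta\kappa_n=\partial_{\mu_1}\lambda_n$. Second, $\int_0^\infty g_t=\frac2\pi\int_0^\infty e^{-tP^2}{\rm d}P$. Third, Fubini's theorem applies to $G_1$ because $|\sin Px|\le Px$. We obtain
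\[
\zeta(t)=\int e^{-t\lambda}\,\nu({\rm d}\lambda),
\]
where $\nu_{\rm ac}$ is the image under $P\mapsto P^2$ of $\frac2\pi\big(G_0+P\int_0^\infty G_1(x)\sin(Px)\,{\rm d}x\big){\rm d}P$. At this stage $\nu$ is only known to be a signed measure.

Let $a>0$. The operator $T_a\mathbf 1_{\{|c|<R\}}$ is Hilbert--Schmidt for every $R$, so the kernel $T_a(\cdot,x)$ lies in $\cH_+$ for almost every $x$. By Tonelli's theorem and the rotation invariance of the loop measure,
\begin{align*}
\|\bB^{1/2}T_a\|_{\rm HS}^2&=\int\big\langle\bB\,T_a(\cdot,x),T_a(\cdot,x)\big\rangle\,{\rm d}x
=\int_0^\infty e^{-Mt}\,\mathrm M_{t+2a}\big[L_1([0,t])e^{-U}\big]\,{\rm d}t\\
&=\int_0^\infty e^{-Mt}\,t\,\zeta(t+2a)\,{\rm d}t=\int\frac{e^{-2a\lambda}}{(\lambda+M)^2}\,\nu({\rm d}\lambda).
\end{align*}
The left side is the Laplace transform, at $2a$, of the positive measure on the left of \eqref{nu}. Uniqueness of Laplace transforms gives \eqref{nu}.

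By Lemma \ref{l:pos}, $\mathbf 1_E(\bK)=0$ if and only if $\nu(E)=0$. The last assertions follow.
\end{proof}

\section{Primary eigenstates}\label{s:prim}

We call $F$ \emph{primary} if $\bS_fF=f'(0)^{\bH_+}F$ for all $f\in\mathcal S$.

\subsection{Generalized eigenstates}
Put $\psi_k=J(e^{-kc}-e^{kc})$, so that $T^D\psi_k=e^{k^2}\psi_k$. Put also $\mathcal R(k)=(T^D-e^{k^2})^{-1}$. We define
\begin{equation}\label{psi}
\Psi_k=\psi_k-(T-e^{k^2})^{-1}V\psi_k=(1+\mathcal R(k)V)^{-1}\psi_k .
\end{equation}
It satisfies $T\Psi_k=e^{k^2}\Psi_k$.

\begin{lemma}\label{l:cont}
Formula \eqref{psi} defines a meromorphic function on a connected open set that contains $[0,\infty)$ and all $iP$ with $P\in\R$, $P^2\notin\{1,2,\dots\}$. For $\operatorname{Re}k\ge0$ it takes values in $\cH^\rho$ for every $\rho>\operatorname{Re}k$. Moreover:
\begin{enumerate}
\item The poles on $(0,\infty)$ are simple and lie among the points where $k^2=\kappa_n^2-j$, with $n\in\cN$, $j\ge0$. The residues are eigenvectors of $\bK$ with eigenvalue $-k^2$.
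\item The map $u\mapsto\int_0^\infty u(P)\Psi_{iP}\,\frac{{\rm d}P}{2\pi}$ extends to an isometry from $L^2(\R_+,\frac{{\rm d}P}{2\pi})$ into $\cH_+$. It intertwines multiplication by $P^2$ with $\bK$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Near the positive axis.} Let $k_*>0$ and $\max(0,k_*-\eps)<\rho<k_*$. By \eqref{V}, $V\psi_k\in\cH^\rho$ for $k$ near $k_*$. On $\cH^\rho$ the operator $T^D$ has norm at most $e^{\rho^2}$, and $V$ is compact. So the resolvent of $T$ on $\cH^\rho$ is meromorphic in $\{|z|>e^{\rho^2}\}$, with principal parts of finite rank.

On $\cH^\rho\cap\cH_+$ this resolvent agrees with the resolvent on $\cH_+$. This holds for large $z$ by the Neumann series, and then for all $z$ by continuation. Hence its poles are simple and lie at eigenvalues of $T$ on $\cH_+$, and its residues take values in the eigenspaces. With Proposition \ref{p:nu}, this proves (1). It also shows that
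\begin{equation}\label{radius}
\text{the spectral radius of $T$ on $\cH^\rho$ is at most }e^{\max(\rho,\kappa_+)^2}.
\end{equation}

\emph{Near the imaginary axis.} Let $\mathcal X=e^{\eps|c|}\cH_+$ and $\mathcal X'=e^{-\eps|c|}\cH_+$. By \eqref{V}, $V:\mathcal X\to\mathcal X'$ is compact. The function $(e^{-y}-1)^{-1}+y^{-1}$ is holomorphic and bounded on closed substrips of $\{|\operatorname{Im}y|<2\pi\}$. Therefore
\[
\mathcal R(k)=-e^{-k^2}(\bK_D+k^2)^{-1}+\mathcal E(k^2),
\]
where $\mathcal E$ is a holomorphic family of bounded operators on $\cH_+$ for $|\operatorname{Im}k^2|<2\pi$. On $\ker(\mathbf P-j)$, the kernel of $(\bK_D+k^2)^{-1}$ is
\begin{equation}\label{green}
\frac{e^{-\omega|c-c'|}-e^{\omega(c+c')}}{2\omega},\qquad\omega=\sqrt{k^2+j},\quad c,c'<0 .
\end{equation}
So $\mathcal R(k):\mathcal X'\to\mathcal X$ is holomorphic in $\{0<\operatorname{Re}k<\eps,\ |\operatorname{Im}k^2|<2\pi\}$. It continues to a neighborhood of each $iP$ with $P^2\notin\{1,2,\dots\}$, including $0$.

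For non-real $e^{k^2}$ in this region, $1+\mathcal R(k)V$ is invertible on $\mathcal X$, with inverse $1-(T-e^{k^2})^{-1}V$. The analytic Fredholm theorem gives the continuation of $\Psi_k$. On $\{c>0\}$ we have $\Psi_k=e^{-k^2}V\Psi_k$, which decays faster than any exponential by \eqref{V}. Since $\eps$ can be taken arbitrarily small, this gives the claim on the weights.

\emph{Proof of (2).} Let $u$ be smooth, with compact support away from the thresholds and from the poles of $(1+\mathcal RV)^{-1}$. Such $u$ are dense. Put $F=\int u(P)\psi_{iP}\frac{{\rm d}P}{2\pi}$. Since $\psi_{iP}=-2iJ\sin(Pc)$, we have $\|F\|=\|u\|$.

The wave operator $\lim_{\tau\to-\infty}e^{i\tau T}e^{-i\tau T^D}F$ is also the Abel limit, as $\eta\downarrow0$, of
\[
F+i\int_0^{-\infty}e^{\eta\tau}e^{i\tau T}Ve^{-i\tau T^D}F\,{\rm d}\tau=\int u(P)\Big(\psi_{iP}-(T-e^{-P^2}-i\eta)^{-1}V\psi_{iP}\Big)\frac{{\rm d}P}{2\pi}.
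\]
The right side converges in $\mathcal X$ to $\int u(P)\Psi_{iP}\frac{{\rm d}P}{2\pi}$. Wave operators are isometric and intertwine $T^D$ with $T$, so (2) follows.
\end{proof}

\begin{lemma}\label{l:prob}
Let $\E_x^k$ denote the law of $\tilde\varphi_t$ with the drift $-2kt$ added to the zero mode. For $k>\kappa_+$,
\begin{equation}\label{psiprob}
\Psi_k(x)=e^{-kc}\,\E^k_x[e^{-U_\infty}].
\end{equation}
For all $k$ in its domain, $\bS_f\Psi_k=f'(0)^{\Delta(k)}\Psi_k$. In particular, the residues and the wave packets of Lemma \ref{l:cont} are primary.
\end{lemma}

\begin{proof}
We have $Je^{-kc}-\Psi_k\in\cH^\rho$ for some $\rho\in(0,k)$. By \eqref{radius} and Girsanov's theorem,
\[
e^{-kc}\,\E_x^k\big[e^{-U_n}\mathbf 1_{\{c_n<0\}}\big]=e^{-nk^2}T^n(Je^{-kc})\longrightarrow\Psi_k
\]
in $L^2$ on bounded ranges of $c$, where $c_n$ is the zero mode at time $n$.

Since $k>0$, almost surely $c_n\to-\infty$ and the total area and lengths are finite \cite{HRV}. Thus $U_n\to U_\infty$. As $\kappa_+$ is continuous in the cosmological constants, the displayed convergence also holds for $pU$, with $p>1$ close to $1$. This gives uniform integrability, and \eqref{psiprob} follows.

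By Girsanov's theorem and (A2), the right side of \eqref{psiprob} is the amplitude of the half-disk with the insertion $Q-2k$ at the origin, up to a factor $\Lambda\lambda^{\Delta(k)}$. Gluing a half-annulus to a half-disk gives a half-disk. So (A1) and (A2) show that $\bS_f\Psi_k$ is a multiple of $\Psi_k$, with a factor that does not depend on the cosmological constants. Setting these constants to zero identifies the factor as $f'(0)^{\Delta(k)}$. The identity extends to all $k$ by analytic continuation.
\end{proof}

\subsection{Hexagons}
A \emph{hexagon} is a disk with three Dirichlet half-circles and three Neumann arcs. It has $\varsigma=Q/2$. By (A3) and Proposition \ref{p:est}, if $\mu_B>-\mu_*$ then
\begin{equation}\label{hexL2}
\cA_\Sigma\in\cH^{-\rho_1}\otimes\cH^{-\rho_2}\otimes\cH^{-\rho_3}\qquad\text{whenever }\rho_1+\rho_2+\rho_3<Q/2 .
\end{equation}
We write $\cA_\Sigma(F_1,F_2,F_3)$ for the integral of $\cA_\Sigma$ against $F_1\otimes F_2\otimes F_3$.

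\begin{lemma}\label{l:hex}
For every hexagon $\Sigma$ there are geometric constants $\Lambda,\lambda_1,\lambda_2,\lambda_3$ such that
\begin{equation}\label{hex}
\cA_\Sigma(\Psi_{k_1},\Psi_{k_2},\Psi_{k_3})=\Lambda\prod_{i=1}^3\lambda_i^{\Delta(k_i)}\;C(k_1,k_2,k_3)
\end{equation}
as meromorphic functions, for $\sum_i\max(\operatorname{Re}k_i,0)<Q/2$.
\end{lemma}

\begin{proof}
Suppose $\mu_B>0$ and $k_i>0$. Then $\kappa_+=0$ on each side. By Lemma \ref{l:prob} and (A1), the left side is a three-point function on a disk, and \eqref{hex} follows from (A2).

Both sides are meromorphic in the $k_i$. When the $k_i$ are small and non-real, with positive real part, the left side is analytic in $\mu_B\in(-\mu_*,\infty)^3$. This follows from Proposition \ref{p:est} and \eqref{psi}. So \eqref{hex} extends by analytic continuation.
\end{proof}

\subsection{The bound states}
For $n\ge0$, let $\mathcal D_n$ be the convex set of $s=(s_1,s_2)\in(0,\frac1{2b})^2$ such that $\kappa_n>0$.

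\begin{proposition}\label{p:res}
There is a real analytic map $r_n:\mathcal D_n\to\cH_+$ such that $r_n$ is a primary eigenvector of $\bH_+$ with eigenvalue $h_n$, and $\|r_n\|^2=N_n>0$. Outside finitely many lines $s_1+s_2={\rm const}$, one has $r_n=\Res_{k=\kappa_n}\Psi_k$.
\end{proposition}

\begin{proof}
\emph{Step 1: the reflection coefficient.} Let $|k|$ be small, and let $(\cdot,\cdot)$ be the bilinear pairing. Only the term $j=0$ in \eqref{green} fails to be even in $k$. It gives
\[
\mathcal R(-k)=\mathcal R(k)-\frac{e^{-k^2}}{2k}\,\psi_k\,(\psi_k,\cdot\,).
\]
Since $\psi_{-k}=-\psi_k$, we deduce that $(1+\mathcal R(-k)V)\Psi_k=\tilde R(k)\psi_{-k}$, where
\[
\tilde R(k)=-1+\frac{e^{-k^2}}{2k}(V\psi_k,\Psi_k).
\]
In other words, $\Psi_k=\tilde R(k)\Psi_{-k}$. Insert this in \eqref{hex} with $\mu_B>0$, and compare with \eqref{refl}. This gives $\tilde R=R$ when $\mu_1,\mu_2>0$. For fixed small non-real $k$ with positive real part, both functions are real analytic in $s$. Hence $\tilde R=R$ near $k=0$ for all $s\in(0,\frac1{2b})^2$.

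\emph{Step 2: small $\kappa_n$.} Take $s\in\mathcal D_n$ close to a given point of the line $\kappa_n=0$. Let $\Pi$ be the orthogonal projection on $\ker(\bK+\kappa_n^2)$. By \eqref{psi},
\[
r:=\Res_{\kappa_n}\Psi=\frac{e^{-\kappa_n^2}}{2\kappa_n}\,\Pi V\psi_{\kappa_n},\qquad\text{so that}\qquad \Res_{\kappa_n}R=\frac{e^{-\kappa_n^2}}{2\kappa_n}(V\psi_{\kappa_n},r)=\|r\|^2 .
\]
At $k=\kappa_n$, the four arguments of $S_b$ in \eqref{R} are
\[
-nb,\qquad Q+2\kappa_n+nb,\qquad 2s_1-nb,\qquad 2s_2-nb .
\]
By \eqref{shift},
\[
\Res_{-nb}S_b=\frac1{2\pi}\prod_{j=1}^n\frac{-1}{2\sin\pi jb^2},\qquad
S_b(Q+2\kappa+nb)=\frac{\Gamma_b(Q+2\kappa)}{\Gamma_b(-2\kappa)}\prod_{j=1}^n\big(-2\sin\pi b(2\kappa+jb)\big).
\]
The second identity in \eqref{shift} now gives $\Res_{\kappa_n}R=N_n$.

On all of $\mathcal D_n$ we have $2s_i-nb\in(0,Q)$ and $b(2\kappa_n+nb)<1$. So $N_n$ is positive and real analytic on $\mathcal D_n$.

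\emph{Step 3: continuation.} Another possible pole of $\Psi_k$ could cross $\kappa_n$ as $s$ varies. To remove these poles, set
\[
D(k,s)=\prod_{0\le m<n}\ \prod_{1\le j\le Q^2}(k^2-\kappa_m^2+j),\qquad d(s)=D(\kappa_n,s).
\]
Then $d$ is a non-zero polynomial in $s_1+s_2$. By Lemma \ref{l:cont}, the only possible pole of $D(k,s)\Psi_k$ near $\kappa_n$ is $\kappa_n$ itself, locally uniformly in $s$. Its residue $\tilde r(s)$ is given by a contour integral. It is therefore real analytic in $s$, with values in $\cH^\rho$ for some $\rho<\kappa_n$.

We have $\tilde r=-\mathcal R(\kappa_n)V\tilde r$, and $\mathcal R(\kappa_n)$ is bounded on $\cH^\rho$ for $0\le\rho<\kappa_n$. Iterating this identity and using \eqref{V}, we see that $\tilde r$ is real analytic with values in $\cH_+$.

By Step 2, $\|\tilde r\|^2=d^2N_n$ on an open subset of $\mathcal D_n$, and hence on all of $\mathcal D_n$. So $r_n=\tilde r/d$ is locally bounded, and it extends analytically across the lines $\{d=0\}$. Off these lines it is the residue of $\Psi_k$, and so it is a primary eigenvector by Lemma \ref{l:prob}. On the lines the same properties follow by continuity.
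\end{proof}

\section{Descendants and completeness}\label{s:desc}

Let $m$ be the measure on $(0,\infty)$ which is $\frac{{\rm d}P}{2\pi}$ in the variable $h=Q^2/4+P^2$, plus a unit atom at each $h_n$, $n\in\cN$. Define $W_0:L^2(m)\to\cH_+$ by
\[
W_0u=\int_0^\infty u\big(\tfrac{Q^2}4+P^2\big)\Psi_{iP}\,\frac{{\rm d}P}{2\pi}+\sum_{n\in\cN}u(h_n)\,\frac{r_n}{\sqrt{N_n}} .
\]
By Section \ref{s:prim}, $W_0$ is an isometry whose range consists of primary vectors. It intertwines multiplication by $h$ with $\bH_+$.

\subsection{Descendants}

\begin{lemma}\label{l:gauss}
Let $f,g\in\mathcal S$. For $t$ large, there are $f_1,g_1\in\mathcal S$ and a geometric constant $\Lambda$ such that
\[
\bS_g\,e^{-t\bH_+}\,\bS_f^*=\Lambda\,\bS_{f_1}^*\bS_{g_1}.
\]
The same identity holds in the free theory.
\end{lemma}

\begin{proof}
The adjoint of an amplitude is the amplitude of the mirror image. By (A1), the left side is thus proportional to the amplitude of a half-annulus made of three pieces. Glue a half-disk to each of its two Dirichlet sides. Uniformize the result as the upper half-plane, with the two centers at $0$ and $\infty$.

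The Neumann double of our half-annulus separates $0$ from $\infty$ and has modulus at least $t/2\pi$. For $t$ large it therefore contains a circle centered at $0$, by Teichm\"uller's modulus theorem. After a dilation, this is the unit circle. It cuts the half-annulus into the half-annulus of some $g_1$ and the mirror image of the half-annulus of some $f_1$. We conclude by (A1) and (A2).
\end{proof}

\begin{proposition}\label{p:W}
There is a unique isometry $W:\int^\oplus\cV_h\,m({\rm d}h)\to\cH_+$ such that
\[
W\big(u(h)\,\xi_h(f)\big)=\bS_f^*W_0u
\]
for all $f\in\mathcal S$ and all compactly supported $u\in L^2(m)$. It intertwines $L_0$ with $\bH_+$.
\end{proposition}

\begin{proof}
Fix $f,g$, and put $\lambda=f_1'(0)g_1'(0)$ in Lemma \ref{l:gauss}. Since the range of $W_0$ is primary, for $t$ large we have
\begin{equation}\label{gram}
\big\langle e^{-t\bH_+}\bS_f^*W_0u,\ \bS_g^*W_0u'\big\rangle=\int\Lambda\lambda^h\,u\,\overline{u'}\,{\rm d}m .
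\end{equation}

We compute $\Lambda\lambda^h$ in the free theory. Write $q=e^{-t}$ and $\tilde\lambda=\lambda/q$. The free version of Lemma \ref{l:gauss} is an identity between kernels that are invariant under translations in $c$, so it holds on each fibre. By (A4), for every $h>Q^2/4$,
\begin{equation}\label{series}
\Lambda\,\tilde\lambda^h=\sum_{j\ge0}q^j\,\sigma_j(h;f,g).
\end{equation}
The right side is holomorphic in $|q|<1$ and positive at $q=0$. Comparing two values of $h$, we see that $\Lambda$ and $\tilde\lambda$ extend to holomorphic, non-vanishing functions of $q$ near $0$, with $\tilde\lambda(0)=f'(0)g'(0)$.

Each Taylor coefficient of $\Lambda\tilde\lambda^h$ is thus $(f'(0)g'(0))^h$ times a polynomial in $h$. The same is true of $\sigma_j(h;f,g)$. Hence \eqref{series} holds for all $h>0$ when $q$ is small, locally uniformly in $h$. For $t$ large, the right side of \eqref{gram} therefore equals
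\[
\sum_j\int e^{-t(h+j)}\,\sigma_j(h;f,g)\,u\,\overline{u'}\,{\rm d}m .
\]

When $f=g$ and $u=u'$, both sides are Laplace transforms of positive measures, so the identity holds for all $t\ge0$. In particular $u\,\xi(f)$ belongs to the direct integral. In the general case, the identity then extends to all $t\ge0$ by analyticity. Its case $t=0$ says that $W$ preserves inner products.

Finally, $e^{-tL_0}\xi(f)=\xi(f(e^{-t}\,\cdot))$. This gives the intertwining property. It also allows us to separate the levels. Since the $\xi_{h,j}(f)$ span each level, the vectors $u\,\xi(f)$ are total.
\end{proof}

\subsection{Completeness}

\begin{proof}[Proof of Theorem \ref{t:spec}]
The range of $W$ reduces $\bK$. Let $\mathcal K$ be its orthogonal complement. We show that $\mathcal K=0$.

By Proposition \ref{p:nu}, $\bK$ has no singular continuous spectrum. On the range of $W$, the absolutely continuous multiplicity is $\sum_{j<\lambda}p(j)$. This is finite and equal to the full multiplicity \eqref{mult}. So $\bK$ has no absolutely continuous spectrum on $\mathcal K$, and $\mathcal K$ is spanned by eigenvectors.

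Let $X$ be a vector of level $j$ in $W\cV_{h_n}$, and let $\lambda=\lambda_n+j$. We can write
\[
X=\chi(\bH_+)\sum_i\alpha_i\,\bS_{f_i}^*r_n ,
\]
where the sum is finite, and $\chi$ is continuous, equal to $1$ near $h_n+j$, and supported within distance $1/2$ of this point. For $\mu_1'$ close to $\mu_1$, the same formula defines an eigenvector $X'$ of the corresponding operator $\bK'$, with eigenvalue $\lambda'=\lambda_n'+j$. By Propositions \ref{p:semi} and \ref{p:res}, $X'\to X$ as $\mu_1'\to\mu_1$.

Divide the identity
\[
\big\langle\big((\bK+M)^{-1}-(\bK'+M)^{-1}\big)X,X'\big\rangle=\Big(\frac1{\lambda+M}-\frac1{\lambda'+M}\Big)\langle X,X'\rangle
\]
by $\mu_1'-\mu_1$ and pass to the limit. This gives
\[
\langle\bB X,X\rangle=\frac{\partial_{\mu_1}\lambda_n}{(\lambda+M)^2}\,\|X\|^2 .
\]
So level $j$ of $W\cV_{h_n}$ contributes $p(j)\,\partial_{\mu_1}\lambda_n/(\lambda+M)^2$ to the trace in \eqref{nu}, for $E=\{\lambda\}$. Summing over the pairs $(n,j)$ with $\lambda_n+j=\lambda$, we already obtain the whole right side of \eqref{nu}. Hence $\langle\bB F,F\rangle=0$ for every eigenvector $F\in\mathcal K$. Lemma \ref{l:pos} gives $\mathcal K=0$, and $W$ is unitary.

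It remains to check the action of $\bS_g$. Let $X$ be a vector of the direct integral with finite level and compact support in $h$. Then
\[
\big\langle\bS_gWX,\,W(u\,\xi(f))\big\rangle=\big\langle WX,\,\bS_{f\circ g}^*W_0u\big\rangle=\big\langle X,\,u\,\xi(f\circ g)\big\rangle=\big\langle\pi(g)X,\,u\,\xi(f)\big\rangle .
\]
Since the vectors $u\,\xi(f)$ are total, $\bS_gWX=W\pi(g)X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bound}]
Finiteness and continuation are given by Lemmas \ref{l:cont} and \ref{l:prob}. A residue of $\Psi_k$ on $(0,\infty)$ is a primary eigenvector. By Theorem \ref{t:spec} and irreducibility, such a vector is a multiple of some $r_n$. So the only possible poles are the $\kappa_n$.

Consequently $\Res_{\kappa_n}\Psi$ is the integral of $\Psi_k$ over a contour that is locally independent of $s$, and it is continuous on $\mathcal D_n$. By Proposition \ref{p:res}, it equals $r_n$ everywhere on $\mathcal D_n$.
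\end{proof}

\section{The conformal bootstrap}\label{s:boot}

Let $\Sigma$ be a compact connected surface with Neumann boundary. It carries finitely many boundary insertions $y$, possibly none, with weights $Q-2k_y$. Let $\mu_B>-\mu_*$ be constant on each component of the boundary minus the insertions. We assume that $k_y>\kappa_+$, where $\kappa_+$ is computed from the two arcs adjacent to $y$.

Cut $\Sigma$ along disjoint boundary cuts $e$ into pieces $\Sigma_v$. By (A2) we may take the metric admissible near the cuts. We assume that:
\begin{itemize}
\item each piece is a disk with three ends, an end being a cut or an insertion;
\item each cut bounds two different pieces;
\item each piece satisfies the Seiberg bound $\sum_{y\in\Sigma_v}k_y<Q/2$.
\end{itemize}
The two arcs met by a cut $e$ determine a set $\cN$, numbers $\kappa_n,N_n$ and a measure $m_e$ as above. Let $\mathbf h=(h_e)_e$ be a collection of weights, one for each cut.

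\medskip\noindent\textbf{Structure constants.} Each piece has a constant $C$, with one variable for each end. We define $C_v(\mathbf h)$ as follows. First apply $N_n^{-1/2}\Res_{k=\kappa_n}$ in the variable of each cut with $h_e=h_n$. Then evaluate the variable of each insertion at $k_y$. Finally, if $h_e=Q^2/4+P^2$, evaluate the variable of $e$ at $iP$ on one side of the cut and at $-iP$ on the other.

\medskip\noindent\textbf{Conformal blocks.} Attach to each cut $e$ of $\Sigma_v$ the half-annulus representing $\bS_{f_e}^*$, and close it with a half-disk carrying an insertion of conformal weight $h_e$. The result is a disk with three insertions. By (A1) and (A2), its correlation function is $C$ times a factor
\[
w_v(\mathbf f;\mathbf h)=\Lambda\prod_e\lambda_e^{h_e}\prod_y\lambda_y^{\Delta(k_y)},
\]
with geometric constants depending on $\mathbf f=(f_e)_e$. The \emph{chiral vertex} $\omega_v(\mathbf h)$ is the multilinear form on $\prod_e\cV_{h_e}$ characterized by
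\begin{equation}\label{ward}
\omega_v(\mathbf h)\big((\xi_{h_e}(f_e))_e\big)=w_v(\mathbf f;\mathbf h).
\end{equation}
These are the Ward identities in integrated form. Countably many $\mathbf f$ suffice to determine $\omega_v$.

The \emph{conformal block} $\mathcal F(\mathbf h)$ is the contraction of the $\omega_v(\mathbf h)$ along the cuts, using real orthonormal bases of the $\cV_{h_e}$, multiplied by the geometric constants from (A1). It depends on the geometry, on $\mathbf c_L$ and on the conformal weights, but not on $\mu$ or $\mu_B$.

\begin{theorem}[\textbf{Conformal bootstrap}]\label{t:boot}
Under the above assumptions, the correlation function is finite. For almost every $\mathbf h$ with $C_v(\mathbf h)\ne0$, the form $\omega_v(\mathbf h)$ exists and is Hilbert--Schmidt. Moreover
\[
\Big\langle\prod_yV_{Q-2k_y}(y)\Big\rangle_\Sigma=\int\prod_vC_v(\mathbf h)\;\mathcal F(\mathbf h)\,\prod_em_e({\rm d}h_e),
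\]
and the integral converges absolutely. The integrand is taken to be $0$ where some $C_v$ vanishes.
\end{theorem}

\begin{proof}
Remove a small half-disk around each insertion of $\Sigma_v$. By Lemma \ref{l:prob}, (A1) and (A2), the amplitude $\cA_{\Sigma_v}$ is a hexagon amplitude paired with the $\Psi_{k_y}$, up to a factor $\Lambda\prod_y\lambda_y^{\Delta(k_y)}$. By \eqref{hexL2} and the Seiberg bound, $\cA_{\Sigma_v}$ lies in $\bigotimes_e\cH^{-\rho}$ for all small $\rho\ge0$.

By (A1), the correlation function is a geometric constant times the contraction of the tensors $\cA_{\Sigma_v}\in\bigotimes_e\cH_+$. Each variable appears in exactly two of these tensors. So the Cauchy--Schwarz inequality shows that the contraction converges absolutely.

The contraction is unchanged if, on each cut, we pull back the two tensors by $W$ and by its complex conjugate. Let $a_v(\mathbf h)$ be the resulting square integrable family of Hilbert--Schmidt forms. We have $\overline{\Psi_{iP}}=\Psi_{-iP}$, and $r_n$ is real. By Proposition \ref{p:W}, for each $\mathbf f$ and almost every $\mathbf h$,
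\[
a_v(\mathbf h)\big((\xi_{h_e}(f_e))_e\big)=\cA_{\Sigma_v}\big((\bS_{f_e}^*\Xi_e)_e\big),
\]
where $\Xi_e=\Psi_{\pm iP}$ if $h_e=Q^2/4+P^2$, and $\Xi_e=r_n/\sqrt{N_n}$ if $h_e=h_n$.

Gluing half-annuli to a hexagon gives another hexagon, so Lemma \ref{l:hex} applies to the right side. To reach the discrete values, we take the residues in \eqref{hex} one variable at a time, keeping the other variables small. This is allowed because $\kappa_n<Q/2$. By Theorem \ref{t:bound}, each residue replaces $\Psi_k$ by $r_n\in\cH_+$. By \eqref{hexL2}, the identity then continues in the remaining variables, as long as their real parts add up to less than $Q/2$. We obtain
\[
a_v(\mathbf h)\big((\xi_{h_e}(f_e))_e\big)=C_v(\mathbf h)\,w_v(\mathbf f;\mathbf h).
\]

Comparing with \eqref{ward} gives $a_v=C_v\,\omega_v$ almost everywhere. Contracting the $a_v$ yields the formula. The integral of the absolute value of the integrand is at most a geometric constant times $\prod_v\|\cA_{\Sigma_v}\|_{L^2}$.
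\end{proof}

\end{document}
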